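# Metric quasiconformality does not imply quasisymmetry in Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every smooth diffeomorphism between domains of separable infinite-dimensional Hilbert space can be finely approximated by homeomorphisms whose linear dilatation equals 1 at every point. It can also be finely approximated by smooth diffeomorphisms with dilatation arbitrarily close to 1. This answers negatively the question whether quasiconformal self-homeomorphisms of Hilbert space are quasisymmetric. It also shows that two domains are 1-quasiconformally equivalent exactly when they are homotopy equivalent.

## 1. Introduction

Let $\mathcal H$ be the real separable infinite-dimensional Hilbert space. A *domain* is a nonempty connected open set, and *smooth* means $C^\infty$ in the Fréchet sense. The linear dilatation of a homeomorphism $f$ between domains is
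$$H_f(x)=\limsup_{r\to0}\frac{\sup\{|f(y)-f(x)|:|y-x|\le r\}}{\inf\{|f(y)-f(x)|:|y-x|\ge r\}}.$$
The map is *(metrically) quasiconformal* if $H_f$ is bounded. It is *quasisymmetric* if, for some homeomorphism $\eta$ of $[0,\infty)$,
$$|x-y|\le t|x-z|\quad\Longrightarrow\quad |f(x)-f(y)|\le\eta(t)|f(x)-f(z)|.$$
For an invertible operator put $\ell(A)=\|A^{-1}\|^{-1}$ and $H(A)=\|A\|/\ell(A)$. A diffeomorphism satisfies $H_f=H(Df)$.

### The problem and previous results

Quasiconformal self-homeomorphisms of $\mathbb R^n$, $n\ge2$, are quasisymmetric. This infinitesimal-to-global principle goes back to Gehring [Ge]. Heinonen and Koskela extended it to Carnot groups and Loewner spaces [HK1, HK2]; see [BKR, EKN] for later refinements. These results all rely on a finite-dimensional measure.

Does the principle hold in Hilbert space? The question arises from Väisälä's dimension-free theory [V1, V2] and the work of Heinonen and Koskela. To my knowledge it has remained open, even for smooth maps. The known positive results in infinite dimensions assume more than a pointwise bound.

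* Väisälä proved that *freely* quasiconformal homeomorphisms between Banach spaces are quasisymmetric [V1, V2]. This hypothesis, like its recent characterizations [HWY, LRYZ], gives uniform control on balls of a definite size.
* Nevanlinna proved that $C^4$ conformal maps of Hilbert space are Möbius transformations [Ne]. In $\mathbb R^n$, $n\ge3$, the condition $H_f\equiv1$ suffices [Ge, Re].

### New results

Call a homeomorphism $g:\Omega\to\Omega'$ *metrically conformal* if there is a continuous $\rho:\Omega\to(0,\infty)$ such that
$$\lim_{\substack{y,z\to x\\ y\ne z}}\frac{|g(y)-g(z)|}{|y-z|}=\rho(x)\qquad\text{for every }x\in\Omega. \tag{1}$$
Then $g$ is locally bi-Lipschitz, $g^{-1}$ is metrically conformal, and $H_g\equiv1$.

**Theorem 1.** *Let $f:\Omega\to\Omega'$ be a smooth diffeomorphism between domains in $\mathcal H$, and let $\varepsilon:\Omega\to(0,\infty)$ be continuous.*

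*(a) There is a smooth diffeomorphism $g:\Omega\to\Omega'$ with $|g-f|<\varepsilon$ and $H_g<1+\varepsilon$ everywhere.*

*(b) There is a metrically conformal homeomorphism $g:\Omega\to\Omega'$ with $|g-f|<\varepsilon$ and $e^{-\varepsilon}\ell(Df)\le\rho\le e^{\varepsilon}\|Df\|$.*

**Corollary 2.** *Let $\varepsilon>0$.*

1. *Some metrically conformal homeomorphism of $\mathcal H$ onto itself is not quasisymmetric. The same holds for some smooth diffeomorphism with dilatation less than $1+\varepsilon$.*
2. *Some homeomorphism $g$ of $\mathcal H$ onto itself has $H_g\equiv1$ and $H_{g^{-1}}(0)=\infty$.*
3. *Every bounded invertible linear operator is a uniform limit of bi-Lipschitz metrically conformal homeomorphisms of $\mathcal H$. In particular, such maps need not be Möbius.*
4. *Two domains in $\mathcal H$ admit a metrically conformal homeomorphism between them if and only if they are homotopy equivalent. This applies, for example, to the unit ball and $\mathcal H$.*
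5. *Some smooth local diffeomorphism $g:\mathcal H\to\mathcal H$ with $H(Dg)<1+\varepsilon$ is neither injective nor surjective.*

Part 1 answers the question. Part 5 shows that Zorich's global homeomorphism theorem [Z1] fails in $\mathcal H$, and it contradicts the extension stated in the preprint [Z2]. That preprint works with preimages of three-dimensional subspaces. Such a preimage need not be conformally parabolic: for a quasiconformal diffeomorphism of $\mathcal H$ onto the ball, it is quasiconformally a 3-ball.

The method also gives a finite-dimensional result. Iwaniec [Iw] discovered that linear dilatation is not lower semicontinuous in $\mathbb R^n$, $n\ge3$. A homeomorphic limit of maps with dilatation at most $M$ still has dilatation at most $M^{2-2/n}$ almost everywhere. Indeed, the inner and outer dilatations are lower semicontinuous, are at most $H^{n-1}$, and have product $H^n$. Gehring and Iwaniec [GI] improved the bound to $\big(\tfrac12(M+M^{n-1})\big)^{2/n}$, which also tends to $M^2$ as $n\to\infty$.

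The best examples I know, due to Hashemi and Martin [HM], gain a factor approaching $\sqrt2$. (In [HM] the $\frac12$ in the upper bound is printed outside the power, a reading that the identity map rules out.) We show that the limiting bound $M^2$ is sharp.

**Theorem 3.** *Let $M>1$ and $1\le M'<M^2$. For all large $n$, some linear map $L$ of $\mathbb R^n$ with $H(L)=M'$ is a uniform limit of smooth diffeomorphisms with dilatation less than $M$ everywhere.*

### Method

The scheme resembles that of Buczolich, Hanson, Rmoutil and Zürcher [BHRZ, §3], who control the scaled oscillation of a real function at *every* point. They treat a countable family of sets one at a time with ever finer corrections. Later corrections vanish on the sets already treated, and nested *envelopes* preserve earlier estimates in the limit.

Here the envelopes bound the stretching of the derivative. We narrow an envelope in two steps.

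First, a variant of a construction of Moulis [Mo] moves the stretching in all but finitely many directions to the middle of the envelope. Second, we use these spare directions to pull in the top or the bottom of the spectrum, the choice depending on the point. The second step uses corrugations in the sense of Nash and Gromov [Gr], in directions of the kind found in [Iw, HM]. Proposition 4 is the new ingredient that makes the gain independent of the number of directions to be corrected.

### Conventions

We write $(v\otimes b)h=\langle b,h\rangle v$. A *cutoff* for a ball is a smooth function into $[0,1]$ with bounded derivative, equal to 1 on the concentric quarter ball and to 0 off the concentric half ball.

Suppose a ball in $\Omega$ is given about each point of $\Omega$. Countably many of their quarter balls cover $\Omega$. If $\beta_j$ are the corresponding cutoffs, then
$$\pi_j=\beta_j\prod_{i<j}(1-\beta_i)$$
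is a locally finite smooth partition of unity, and each $\pi_j$ has bounded derivative. In particular, a smooth function can be inserted between any continuous functions $a<a'$, and disjoint closed sets can be separated by smooth functions.

## 2. A proposition about matrices

Fix $\theta\in(0,1)$. Let $\psi(s)=s^4/(1-s^2)$ on $(-1,1)$. Fix a smooth $\varphi:\mathbb R\to[0,\infty)$ that vanishes on $(-\infty,\theta/2]$ and has $\varphi'>0$ on $(\theta/2,\infty)$.

For a finite-dimensional Euclidean space $E$, the space of *states* is the open set
$$\mathcal X_E=\{(d,B): d>0,\ B\in GL(E),\ e^{-d}<\ell(B)\le\|B\|<e^d\}.$$
If $B$ has singular values $\sigma_i$, put $s_i=d^{-1}\log\sigma_i$ and
$$\Psi=\sum_i\psi(s_i),\qquad P=\sum_i\varphi(s_i),\qquad Q=\sum_i\varphi(-s_i).$$
These are traces of smooth functions of the symmetric matrix $(2d)^{-1}\log B^*B$, so they are smooth on $\mathcal X_E$.

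When $E$ is a subspace of a larger space, including $\mathcal H$, we identify $B$ with $B\oplus I$. This does not change $\Psi$, $P$ or $Q$.

If $PQ\le\varphi(\theta)^2$, then either all $s_i\le\theta$ or all $s_i\ge-\theta$. Hence
$$PQ\le\varphi(\theta)^2\quad\Longrightarrow\quad H(B)<e^{(1+\theta)d}, \tag{2}$$
and the same bound holds for $B\oplus I$.

A *move* consists of a vector $b\in E$ and smooth compactly supported maps $v,w:\mathcal X_E\to E$. Writing
$$\gamma(p,t)=v(p)\cos t+w(p)\cos2t,$$
we require that $(d,B+\zeta\gamma(p,t)\otimes b)\in\mathcal X_E$ for all $p=(d,B)\in\mathcal X_E$, $t\in\mathbb R$ and $\zeta\in[0,1]$. *Playing* the move with *phase* $t$ replaces $p$ by $(d,B+\gamma(p,t)\otimes b)$. The move is *idle* at $p$ if $v(p)=w(p)=0$.

**Proposition 4.** *Let $\mathcal K\subset\mathcal X_{E_0}$ be compact and let $0<\eta_-<\eta_+$. For every $E\supset E_0$ of sufficiently large finite dimension, there is a finite list of moves on $\mathcal X_E$ such that:*

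* *every move is idle wherever $PQ\le\eta_-$;*
* *playing the list in order, from any state in $\mathcal K$ and with any phases, ends at a state with $PQ\le\eta_+$.*

**Proof.** Put
$$\eta=\tfrac12(\eta_-+\eta_+),\qquad C_0=1+\max_{\mathcal K}\Psi,\qquad T=\frac{C_0}{\eta_+-\eta},$$
and let $J\subset(0,\infty)$ be a compact interval containing the values of $d$ on $\mathcal K$. Define
$$\Phi_\tau=\Psi+\tau(PQ-\eta)-C_0,$$
$$R=\{(\tau,p):0\le\tau\le T,\ d\in J,\ \Phi_\tau(p)\le0\},\qquad Z=R\cap\{PQ\ge\eta\}.$$
On $R$ we have $\Psi\le C_1:=C_0+T\eta$. Since $\psi$ blows up at $\pm1$, both $R$ and $Z$ are compact. Let $N=\dim E$, and let $\partial$ denote differentiation with respect to $B$.

*Step 1: a concave rank-one direction.* We claim that, if $N$ is large, then at each $(\tau,p)\in Z$ there are $b,v,w\in E$ with
$$\partial\Phi_\tau[v\otimes b]=0,\qquad \partial^2\Phi_\tau[v\otimes b,v\otimes b]<0,\qquad \partial\Phi_\tau[w\otimes b]\ne0. \tag{3}$$
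In this step, $c>0$ and all implied constants depend only on $\theta,\varphi,J,T,C_1$. In particular they do not depend on $N$.

The bound $\Psi\le C_1$ gives $|s_i|\le1-c$ and bounds the number of indices with $|s_i|>\theta/2$. Thus $P,Q=O(1)$. Since $PQ>0$, we can label the singular values so that
$$s_1>\theta/2,\qquad s_2<-\theta/2,\qquad \psi(s_3)\le C_1/(N-2).$$
The function $\Phi_\tau$ is invariant under left and right orthogonal multiplication, and so is the claim. We may therefore assume that $B=\operatorname{diag}(\mu_i)$, where
$$\mu_3=-\sigma_3,\qquad \mu_i=\sigma_i\quad(i\ne3).$$

Freeze $P$ and $Q$ at their values at $p$, and set
$$h(\mu)=\psi(s)+\tau Q\varphi(s)+\tau P\varphi(-s),\qquad s=d^{-1}\log|\mu|.$$
Then
$$h'(\mu_1)\ge c,\qquad h'(\mu_2)\le-c,\qquad \sigma_1-\sigma_2\ge c,\qquad c\le\sigma_i\le1/c,$$
and $h',h''=O(1)$ at $\mu_1$ and $\mu_2$.

Let $\alpha\in(0,\frac12)$. As $N\to\infty$ we have $s_3\to0$ uniformly on $Z$, and $\psi'(0)=\psi''(0)=0$. So for all $N$ large in terms of $\alpha$,
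$$|s_3|<\theta/2,\qquad |h'(\mu_3)|+|h''(\mu_3)|\le\alpha^2.$$
Put
$$m_1=\frac{\alpha}{h'(\mu_1)},\qquad m_2=-\frac{\alpha+h'(\mu_3)}{h'(\mu_2)},\qquad m_3=1,\qquad v=b=\sum_{i=1}^3\sqrt{m_i}\,e_i.$$
The numbers $m_1,m_2$ are positive and $O(\alpha)$.

The matrices $B+\lambda\, b\otimes b$ are symmetric, so their singular values are the absolute values of their eigenvalues. Let dots denote $\lambda$-derivatives at 0. The Daleckii–Krein formula [Bh, §V.3] gives
$$\dot\Phi_\tau=\sum_{i\le3}h'(\mu_i)m_i=0,\qquad
\ddot\Phi_\tau=\sum_{i,j\le3}h'[\mu_i,\mu_j]\,m_im_j+2\tau\dot P\dot Q.$$
Here $h'[\mu,\mu']=(h'(\mu)-h'(\mu'))/(\mu-\mu')$ and $h'[\mu,\mu]=h''(\mu)$.

We have $\dot P=O(m_1)$ and $\dot Q=O(m_2)$, so the last term is $O(\alpha^2)$. The terms with $i,j\le2$ and the term $i=j=3$ are also $O(\alpha^2)$. The remaining terms give
$$\ddot\Phi_\tau=2\alpha\Big(\frac1{\sigma_1+\sigma_3}-\frac1{\sigma_2+\sigma_3}\Big)+O(\alpha^2)\le-c\alpha+O(\alpha^2).$$
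Fix $\alpha$ so small that this is negative, and then take $N$ large.

Finally, $\Phi_\tau$ is invariant under conjugation by diagonal sign matrices, and these conjugations fix $B$. So $\partial\Phi_\tau$ vanishes on off-diagonal matrices. For $w=e_1$ we get $\partial\Phi_\tau[w\otimes b]=\sqrt{m_1}\,h'(\mu_1)\ne0$. This proves (3).

*Step 2: moves that decrease $\Phi_\tau$ for every phase.* Fix $z_0\in Z$, and take $b,v,w$ as in (3). For $z=(\tau,p)$ near $z_0$ put
$$L_z(y)=\partial\Phi_\tau[y\otimes b],\qquad q_z(y)=\partial^2\Phi_\tau[y\otimes b,y\otimes b],$$
$$v_z=v-\frac{L_z(v)}{L_z(w)}w,\qquad w_z=-\frac{q_z(v_z)}{4L_z(w)}w.$$
Work in a compact neighbourhood of $z_0$ in $\mathbb R\times\mathcal X_E$ on which $PQ>\eta_-$, $L_z(w)\ne0$ and $q_z(v_z)<0$.

Add $(rv_z\cos t+r^2w_z\cos2t)\otimes b$ to $B$. Since $L_z(v_z)=0$, Taylor's formula shows that $\Phi_\tau$ changes by
$$r^2q_z(v_z)\big(\tfrac12\cos^2t-\tfrac14\cos2t\big)+O(r^3)=\tfrac14r^2q_z(v_z)+O(r^3),$$
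uniformly in $z$ and $t$.

Let $r=r(z)\ge0$ be a sufficiently small smooth function, supported in this neighbourhood and positive at $z_0$. For each $\tau$ we obtain a move. At each state it is either idle or strictly decreases $\Phi_\tau$ for every phase. It is idle where $PQ\le\eta_-$.

Finitely many of the sets $\{r>0\}$ cover $Z$. Call the corresponding list of moves the *$\tau$-sweep*, and let $\Sigma=\Sigma(\tau,p,\mathbf t)$ be its outcome from $p$ with phases $\mathbf t$. The map $\Sigma$ is continuous, and
$$\Phi_\tau(\Sigma)\le\Phi_\tau(p). \tag{4}$$
Equality forces every move of the sweep to be idle at $p$. In that case $\Sigma=p$ and $(\tau,p)\notin Z$.

*Step 3: increasing $\tau$.* Consider the triples $(\tau,p,\mathbf t)$ with $(\tau,p)\in R$ and $PQ(\Sigma)\ge\eta$. Taking phases modulo $2\pi$, they form a compact set. On this set $\Phi_\tau(\Sigma)<0$. Otherwise equality would hold in (4), giving $\Sigma=p$ and hence $(\tau,p)\in Z$, a contradiction.

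So $\Phi_\tau(\Sigma)$ is bounded above by a negative constant on this set. Also $PQ$ is bounded on $R$. Therefore, if $\Delta=T/n$ with $n$ large, then
$$\Phi_{\tau+\Delta}(\Sigma)=\Phi_\tau(\Sigma)+\Delta\,(PQ(\Sigma)-\eta)\le0$$
for all $(\tau,p)\in R$ and all phases. When $PQ(\Sigma)<\eta$, this follows directly from (4).

Play the sweeps for $\tau=0,\Delta,\dots,T-\Delta$ in order. Since $\Phi_0<0$ on $\mathcal K$, the final state has $\Phi_T\le0$. Hence $PQ\le\eta+C_0/T=\eta_+$. ∎

## 3. Two ways to change a derivative

The first lemma realizes moves by corrugations. The ambient space may be $\mathcal H$ or $\mathbb R^n$, and $E$ is a finite-dimensional subspace. Call a smooth map from an open set to $\mathcal X_E$ *tame* if its derivative is bounded and its image lies in a compact subset of $\mathcal X_E$.

**Lemma 5.** *On an open set $W$, let $p=(d,B)$ be tame. Let $A$ be a smooth field of invertible operators with $A$, $A^{-1}$ and $DA$ bounded, and let $\zeta:W\to[0,1]$ be smooth with bounded derivative. Given a finite list of moves and $\epsilon>0$, there are a smooth map $y$ and a tame $p'=(d,B')$ such that:*

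* *$|y|\le\epsilon$ and $\|A^{-1}Dy-(B'-B)\|\le\epsilon$;*
* *if $\zeta(x)=1$, then $p'(x)$ results from $p(x)$ by playing the list with some phases;*
* *if $\zeta(x)=0$, or all the moves are idle at $p(x)$, then $y(x)=0$ and $B'(x)=B(x)$.*

**Proof.** For one move, put $t(x)=\nu\langle b,x\rangle$ and
$$y=\nu^{-1}\zeta A\big(v(p)\sin t+\tfrac12w(p)\sin2t\big),\qquad B'=B+\zeta\gamma(p,t)\otimes b.$$
Differentiating the phase in $y$ gives exactly $A(B'-B)$. All other terms of $Dy$, and $y$ itself, are uniformly $O(1/\nu)$. Fix $\nu$ large.

The derivative of $p'$ is bounded. Its image lies in the continuous image in $\mathcal X_E$ of a compact set of triples $(p,\zeta,t)$. Thus $p'$ is tame.

For a list of moves, repeat this construction, dividing $\epsilon$ among the moves, and add the maps $y$. ∎

**Proof of Theorem 3.** Choose $d>0$ and $\theta\in(0,1)$ with $M'<e^{2d}$ and $e^{(1+\theta)d}<M$. Let
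$$L=\operatorname{diag}(\sqrt{M'},1/\sqrt{M'},1,\dots,1).$$
Apply Proposition 4 with $E_0=\mathbb R^2$, $\mathcal K=\{(d,L)\}$, $\eta_+=2\eta_-=\varphi(\theta)^2$ and $E=\mathbb R^n$. Then apply Lemma 5 on $\mathbb R^n$ with $p\equiv(d,L)$, $A=I$ and $\zeta=1$.

The map $g=L+y$ satisfies $|g-L|\le\epsilon$ and $\|Dg-B'\|\le\epsilon$. By (2), for small $\epsilon$ we have $H(Dg)<M$ and $\ell(Dg)\ge e^{-d}/2$. Hadamard's global inverse function theorem shows that $g$ is a diffeomorphism. ∎

The second lemma gives a uniformly small map whose derivative is close to the identity modulo finite rank.

**Lemma 6.** *Let $(e_n)$ be an orthonormal basis of $\mathcal H$ and let $\epsilon>0$. There are a smooth map $u:\mathcal H\to\mathcal H$ and a smooth field $\Theta$ of diagonal operators with $0\le\Theta\le I$ such that*
$$|u|\le\epsilon,\qquad \|Du-\Theta\|\le\epsilon.$$
*Every point has a neighbourhood on which all but finitely many diagonal entries of $\Theta$ are identically 1.*

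**Proof.** Choose a smooth $\vartheta:[0,\infty)\to[0,1]$ that equals 1 near 0, vanishes on $[\epsilon^2,\infty)$, and satisfies $s|\vartheta'(s)|\le\epsilon/4$. A slowly varying function of $\log s$ will do. Put
$$T_n(x)=\sum_{i\ge n}x_i^2,\qquad \Theta(x)=\operatorname{diag}\big(\vartheta(T_n(x))\big),\qquad u(x)=\Theta(x)x.$$
The continuous functions $T_n$ decrease to 0 pointwise. This gives the last assertion, and hence smoothness. If $n$ is the first index with $T_n(x)<\epsilon^2$, then $|u(x)|^2\le T_n(x)<\epsilon^2$.

Fix $x$ and $h$. Put $y_n=T_n^{-1}\sum_{i\ge n}x_ih_i$, with $y_n=0$ if $T_n=0$. Then
$$(Du-\Theta)h=\sum_n2T_n\vartheta'(T_n)\,x_ny_ne_n.$$
It therefore suffices to prove the Hardy-type inequality $\sum x_n^2y_n^2\le4|h|^2$.

Using $T_n-T_{n+1}=x_n^2$ and $T_ny_n-T_{n+1}y_{n+1}=x_nh_n$, we obtain
$$T_ny_n^2-T_{n+1}y_{n+1}^2=2x_ny_nh_n-x_n^2y_n^2-T_{n+1}(y_n-y_{n+1})^2\le2h_n^2-\tfrac12x_n^2y_n^2.$$
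Sum over $n\le m$. By Cauchy–Schwarz, $T_{m+1}y_{m+1}^2\le\sum_{n>m}h_n^2$. Hence $\frac12\sum_{n\le m}x_n^2y_n^2\le2|h|^2$ for every $m$. ∎

## 4. Narrowing the envelope

From now on $\theta=1/4$, and $\Omega$ is a domain in $\mathcal H$.

**Proposition 7.** *Let $f:\Omega\to\mathcal H$ and $d:\Omega\to(0,\infty)$ be smooth. Suppose that $Df=AS$, where $A$ and $S$ are smooth fields of invertible operators and $S$ is self-adjoint with spectrum in $(e^{-d},e^d)$. Suppose that $S=I$ near a relatively closed set $F\subset\Omega$. Let $\omega:\Omega\to(0,\infty)$ be continuous.*

*Then there are a smooth $g:\Omega\to\mathcal H$, equal to $f$ on $F$, and a field $B$ of invertible operators such that*
$$|g-f|<\omega,\qquad\|A^{-1}Dg-B\|<\omega,$$
$$e^{-d}<\ell(B)\le\|B\|<e^d,\qquad H(B)<e^{5d/4}.$$

**Proof.** *Step 1: reduction to locally finitely many directions.* By continuity and the spectral theorem, each point is the centre of a ball $O$, with closure in $\Omega$, having the following properties.

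* On $O$, the fields $A,A^{-1},DA$ are bounded and $\inf_O\omega>0$.
* There is a self-adjoint operator $S_O$ with finite spectrum such that, for all $x\in O$, we have $\|S(x)-S_O\|<\omega(x)/4$ and the spectrum of $S_O$ lies in $(e^{-d(x)},e^{d(x)})$.
* If $O$ meets $F$, then $S_O=I$.

Take countably many such balls $O_j$, $j\ge1$, with operators $S_j$ and a partition of unity $\pi_j$ as in the conventions. Apply Lemma 6 in an eigenbasis of $S_j$, with a parameter $\epsilon_j$, to obtain $u_j$ and $\Theta_j$. Define
$$f_0=f+\sum_j\pi_jA(I-S_j)u_j,\qquad B_0=\sum_j\pi_j\big(S_j(I-\Theta_j)+\Theta_j\big).$$
Then
$$A^{-1}Df_0-B_0=\sum_j\pi_j(S-S_j)+\sum_j\mathcal E_j,$$
where
$$\mathcal E_jh=\pi_j(I-S_j)(Du_j-\Theta_j)h+A^{-1}\,D(\pi_jA)[h]\,(I-S_j)u_j.$$
The error $\mathcal E_j$ vanishes off $O_j$ and has norm at most $C_j\epsilon_j$, with $C_j$ independent of $\epsilon_j$. The same holds for the $j$-th summand of $f_0-f$. Choosing $C_j\epsilon_j<2^{-j-2}\inf_{O_j}\omega$ gives
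$$|f_0-f|<\omega/2,\qquad\|A^{-1}Df_0-B_0\|<\omega/2. \tag{5}$$
On $F$ we have $f_0=f$ and $B_0=I$.

The operator $S_j(I-\Theta_j)+\Theta_j$ is diagonal in the $j$-th basis. Its entries are convex combinations of 1 and eigenvalues of $S_j$. Hence $B_0$ is self-adjoint with spectrum in $(e^{-d},e^d)$. Moreover,
$$B_0-I=\sum_j\pi_j(S_j-I)(I-\Theta_j)$$
locally has range in a fixed finite-dimensional subspace. So every point has a neighbourhood on which $(d,B_0)$ is a tame map into some $\mathcal X_E$.

*Step 2: one ball at a time.* Choose balls $W_k$, $k\ge1$, with closures in $\Omega$, whose quarter balls $V_k$ cover $\Omega$. Take them so small that, on each $W_k$, the map $(d,B_0)$ is tame, the fields $A,A^{-1},DA$ are bounded, and $\inf\omega>0$. Let $\zeta_k$ be a cutoff for $W_k$. Fix numbers
$$0<\eta_0<\eta_1<\eta_2<\dots<\varphi(\theta)^2.$$

We construct smooth $f_k$ and $B_k$ on $\Omega$ with the following properties.

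(i) For every $j$, the restriction of $(d,B_k)$ to $W_j$ is tame, for some $E$ depending on $j$ and $k$.

(ii) $PQ(d,B_k)\le\eta_k$ on $V_1\cup\dots\cup V_k$.

(iii) $f_k=f_{k-1}$ and $B_k=B_{k-1}$ wherever $PQ(d,B_{k-1})\le\eta_{k-1}$.

(iv) Both $|f_k-f_{k-1}|$ and $\|A^{-1}D(f_k-f_{k-1})-(B_k-B_{k-1})\|$ are at most $2^{-k-1}\omega$.

Suppose stage $k-1$ is complete. By (i), the values of $(d,B_{k-1})$ on $W_k$ lie in a compact set $\mathcal K\subset\mathcal X_{E_0}$. Since $\mathcal H$ is infinite-dimensional, it contains a subspace $E\supset E_0$ large enough for Proposition 4 with $\eta_-=\eta_{k-1}$ and $\eta_+=\eta_k$.

Apply Lemma 5 to the resulting moves on $W_k$, with $\zeta=\zeta_k$ and $\epsilon=2^{-k-1}\inf_{W_k}\omega$. Put $f_k=f_{k-1}+y$ and $B_k=B'$ on $W_k$, and change nothing elsewhere. These maps are smooth because the changes vanish off the half ball.

Properties (iii) and (iv) follow from Lemma 5. Property (ii) holds on $V_k$ by Proposition 4, and on the earlier balls by (iii). For (i), note that $B_k-B_{k-1}$ has globally bounded derivative. Also, the values of $(d,B_k)$ on $W_j$ lie in the union of a compact subset of some $\mathcal X_{E'}$ and a compact subset of $\mathcal X_E$. This union is compact in $\mathcal X_{E+E'}$.

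By (ii) and (iii), nothing changes on the open set $V_k$ after stage $k$. Thus $g=\lim f_k$ and $B=\lim B_k$ exist and are smooth. Nothing ever changes on $F$, where $PQ=0$. The error bounds follow from (5) and (iv). The bounds on $B$ follow from (i), (ii) and (2). ∎

Let $f$ be smooth with invertible derivative. An *envelope* for $f$ is a pair of continuous functions $(a^-,a^+)$ with
$$a^-<\log\ell(Df)\le\log\|Df\|<a^+.$$
Its *width* is $a^+-a^-$.

**Proposition 8.** *Let $f:\Omega\to\mathcal H$ have envelope $(a^-,a^+)$. Let $F_0,F_1\subset\Omega$ be disjoint and relatively closed, and let $\delta:\Omega\to(0,\infty)$ be continuous. Then there is a smooth $g$, with $|g-f|<\delta$ and $g=f$ on $F_0$, that has an envelope $(\tilde a^-,\tilde a^+)$ satisfying*
$$a^-\le\tilde a^-<\tilde a^+\le a^+\ \text{ on }\Omega,\qquad \tilde a^+-\tilde a^-\le\tfrac34(a^+-a^-)\ \text{ on }F_1.$$

**Proof.** Choose smooth functions $c,d_0,\kappa$ such that $(c-d_0,c+d_0)$ is an envelope for $f$ and
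$$0<\kappa\le d_0/40,\qquad a^-<c-d_0-2\kappa,\qquad c+d_0+2\kappa<a^+.$$
Polar decomposition gives $Df=e^cUe^Y$, where $U$ is orthogonal and $Y=\frac12\log(Df^*Df)-cI$. Both fields are smooth, and $\|Y\|<d_0$.

Choose a smooth $\chi:\Omega\to[0,1]$ that is 0 near $F_0$ and 1 on $F_1$. Apply Proposition 7 with $F=F_0$ and
$$A=e^cUe^{(1-\chi)Y},\quad S=e^{\chi Y},\quad d=\chi d_0+\kappa,\quad\omega=\min\{\delta,\ e^{-d}(1-e^{-\kappa})\}.$$
Then $Dg=AB(I+G)$ with $\|G\|<1-e^{-\kappa}$. So $I+G$ is invertible and
$$e^{-\kappa}<\ell(I+G)\le\|I+G\|<e^\kappa.$$
Consequently
$$\log\|Dg\|<c+(1-\chi)d_0+d+\kappa=c+d_0+2\kappa<a^+,$$
and similarly $\log\ell(Dg)>a^-$.

On $F_1$ we have $H(A)=1$, and therefore
$$\log H(Dg)<\tfrac54(d_0+\kappa)+2\kappa<\tfrac43d_0<\tfrac23(a^+-a^-).$$
Put $e_*=(a^+-a^-)/24$ and take
$$\tilde a^-=\max\{a^-,\log\ell(Dg)-e_*\},\qquad\tilde a^+=\min\{a^+,\log\|Dg\|+e_*\}.\qquad∎$$

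## 5. Proof of Theorem 1

We first show that small perturbations with a lower bound on the derivative remain bijective.

**Lemma 9.** *Let $f:\Omega\to\Omega'$ be a smooth diffeomorphism between domains, and let $a:\Omega\to\mathbb R$ be continuous. There is a continuous $\delta_0>0$ with the following properties. Let $\mathcal G$ be the class of smooth $g:\Omega\to\mathcal H$ with invertible derivative, $\ell(Dg)\ge e^a$ and $|g-f|\le\delta_0$.*

1. *Every $g\in\mathcal G$ is a diffeomorphism onto $\Omega'$.*
2. *If $g_n\in\mathcal G$ converge uniformly to $g$, then $g$ is a homeomorphism onto $\Omega'$ and $g_n^{-1}\to g^{-1}$ pointwise. For every neighbourhood $V$ of a point $x$, some ball $G$ about $g(x)$ satisfies $g_n^{-1}(G)\subset V$ for all large $n$.*

**Proof.** For $y\in\Omega'$, let $R(y)$ be the supremum of those $r\le1$ such that the ball of radius $r$ about $y$ lies in $\Omega'$ and $(e^{-a}\|Df\|)\circ f^{-1}$ is bounded on it. Then $R$ is positive and 1-Lipschitz. Put $\delta_0=(R\circ f)/10$.

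(1) Let $h=g\circ f^{-1}$. Since $|h(y)-y|\le R(y)/10$, the map $h$ sends $\Omega'$ into itself and is homotopic to the identity along segments in $\Omega'$.

For $z\in\Omega'$, let $G_z$ be the open ball about $z$ of radius $R(z)/10$, and let $K_z\subset\Omega'$ be the closed ball of radius $R(z)/2$. If $h(y)\in G_z$, then
$$|y-z|\le\tfrac1{10}\big(R(z)+|y-z|\big)+\tfrac1{10}R(z),$$
so $y\in K_z$. On $K_z$ we have $\|(Dh)^{-1}\|\le L_z$, with $L_z$ independent of $g$.

A partial lift of a segment in $G_z$ is therefore Lipschitz and stays in the complete set $K_z$. It has a limit at its endpoint and extends by the inverse function theorem. Thus every segment in $G_z$ lifts uniquely from every preimage of its initial point. As in the Hadamard–Lévy theorem, lifting the radii shows that $G_z$ is evenly covered.

Since $\Omega'$ is connected, $h$ is a covering map. Being homotopic to the identity, it is surjective on fundamental groups, and so has one sheet. Also, $h^{-1}$ is $L_z$-Lipschitz on $G_z$.

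(2) Put $h_n=g_n\circ f^{-1}$ and $h=g\circ f^{-1}$. The displacement bound passes to the limit, so $h(\Omega')\subset\Omega'$.

Fix $z$ and let $y_n=h_n^{-1}(z)$. For large $m,n$ we have $h_m(y_n)\in G_z$, whence
$$|y_n-y_m|\le L_z|h_m(y_n)-z|\le L_z\sup|h_m-h_n|.$$
So $y_n$ converges to a point $k(z)\in K_z$, and $h(k(z))=z$. The map $k$ is $L_z$-Lipschitz on $G_z$. If $z=h(y)$, then for large $n$,
$$|h_n^{-1}(z)-y|\le L_z|h(y)-h_n(y)|\to0.$$
Thus $k=h^{-1}$. The last assertion follows from the convergence of $h_n^{-1}$, their common local Lipschitz bound, and the continuity of $f^{-1}$. ∎

**Proof of Theorem 1.** Start with $g_0=f$ and the envelope
$$a_0^-=\log\ell(Df)-\varepsilon,\qquad a_0^+=\log\|Df\|+\varepsilon.$$
Take $\delta_0$ and $\mathcal G$ from Lemma 9 with $a=a_0^-$. Apply Proposition 8 repeatedly, with sets $F_0,F_1$ specified below. This gives maps $g_n$ with nested envelopes $(a_n^-,a_n^+)$, of widths $w_n$, such that
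$$|g_{n+1}-g_n|<2^{-n-2}\min\{\delta_0,\varepsilon,1\}.$$
All $g_n$ lie in $\mathcal G$. By Lemma 9 they converge uniformly to a homeomorphism $g:\Omega\to\Omega'$, and $|g-f|<\varepsilon$.

(a) Put $\varepsilon'=\log(1+\varepsilon)$ and $t_n=1-2^{-n-1}$. In passing from $g_n$ to $g_{n+1}$, use
$$F_0=\{w_n\le t_n\varepsilon'\},\qquad F_1=\{w_n\ge t_{n+1}\varepsilon'\}.$$
A point $x$ cannot lie in $F_1$ at every step, since then $w_n(x)\to0$. So, for some $n$, we have $w_n<t_{n+1}\varepsilon'$ on a neighbourhood of $x$. The widths never increase, so this neighbourhood lies in $F_0$ at every later step.

Thus $g=g_{n+1}$ near $x$. It follows that $g$ is smooth, $g\in\mathcal G$, and $\log H(Dg)<\varepsilon'$. By Lemma 9, $g$ is a diffeomorphism onto $\Omega'$.

(b) Use $F_0=\emptyset$ and $F_1=\Omega$ at every step. Then $w_n\le(3/4)^nw_0$. Hence $a_n^-$ and $a_n^+$ converge locally uniformly to the same continuous function $\log\rho$, which lies between $a_0^-$ and $a_0^+$.

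Fix $x$ and $\kappa>0$. Since the envelopes are continuous and nested, there is a ball $V$ about $x$ such that, for all large $n$,
$$e^{-\kappa}\rho(x)\le\ell(Dg_n)\le\|Dg_n\|\le e^\kappa\rho(x)\quad\text{on }V.$$
So $g$ is $e^\kappa\rho(x)$-Lipschitz on $V$.

Take the ball $G$ from Lemma 9(2). For large $n$, the map $g_n^{-1}$ is $e^\kappa/\rho(x)$-Lipschitz on $G$, and hence so is $g^{-1}$. For distinct $y,z\in V\cap g^{-1}(G)$ we obtain
$$e^{-\kappa}\rho(x)\le\frac{|g(y)-g(z)|}{|y-z|}\le e^\kappa\rho(x).$$
This proves (1). ∎

## 6. Proof of Corollary 2

**Part 1.** Let $e_0,e_1,\dots$ be an orthonormal basis, and let $\Pi$ be the orthogonal projection onto $e_0^\perp$. Choose a smooth $\beta$ with $\beta(0)=1$ and $\beta=0$ on $[1/16,\infty)$. Put
$$f(x)=x+\sum_{n\ge1}n\,\beta(|\Pi x-e_n|^2)\,e_0.$$
The sum is locally finite and depends only on $\Pi x$. So $f$ is a smooth diffeomorphism, whose inverse subtracts the same sum.

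Apply either part of Theorem 1 with tolerance $\min\{\varepsilon,1\}$. Then $|g(e_n)|\ge n-1$. Although $|e_n|=|e_1|$, we have
$$\frac{|g(e_n)-g(0)|}{|g(e_1)-g(0)|}\to\infty.$$
Thus $g$ is not quasisymmetric.

**Part 2.** For $s\in\mathbb R$ and $|\xi|=1$, define
$$f(e^{-s}\xi)=\exp\big(-s^3-(1+\xi_1^2)s\big)\,\xi.$$
This is a smooth diffeomorphism of $\mathcal H\setminus\{0\}$. Theorem 1(b) gives a metrically conformal self-homeomorphism $G$ of this domain with $|G-f|<|f|/2$. Setting $G(0)=0$ extends it to a homeomorphism of $\mathcal H$. Since
$$|G(e^{-s}e_2)|\,/\,|G(e^{-s}e_1)|\ge e^s/3,$$
we have $H_G(0)=\infty$.

Let $g=G^{-1}$. Away from 0 it is metrically conformal. If $x=G(e^{-s}\xi)$ and $s\to\infty$, then $\log(1/|x|)=s^3+O(s)$, uniformly in $\xi$. Therefore
$$|g(x)|=(1+o(1))\exp\big(-(\log(1/|x|))^{1/3}\big)\qquad(x\to0).$$
The exponential is an increasing function of $|x|$ alone, so $H_g(0)=1$.

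**Part 3.** Apply Theorem 1(b) to the operator $L$ with constant tolerance. Then $\rho$ is bounded above and away from 0. Since $\mathcal H$ is convex, $g$ and $g^{-1}$ are Lipschitz. A Möbius self-map of $\mathcal H$ is a similarity, and a similarity at bounded distance from $L$ has linear part $L$. So $g$ is not Möbius if $H(L)>1$.

**Part 4.** Homotopy equivalent separable metrizable smooth manifolds modelled on $\mathcal H$ are smoothly diffeomorphic [BK, EE]. Apply Theorem 1(b) to such a diffeomorphism. The converse is immediate. For the ball and $\mathcal H$ one can start directly from $x\mapsto x/\sqrt{1-|x|^2}$.

**Part 5.** Choose $\epsilon>0$ with $(1+\epsilon)^2<1+\varepsilon$. Write $\mathcal H=\mathbb C\oplus\mathcal H'$ and put $\Omega'=(\mathbb C\setminus(-\infty,0])\times\mathcal H'$. This domain is diffeomorphic to $\mathcal H$. So Theorem 1(a) gives a smooth diffeomorphism $G:\mathcal H\to\Omega'$ with $H_G<1+\epsilon$.

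The map
$$k(re^{it},y)=(re^{i(1+\epsilon)t},y),\qquad r>0,\ |t|<\pi,$$
is a local diffeomorphism with $H(Dk)=1+\epsilon$. It is not injective, and it omits 0. Take $g=k\circ G$. ∎
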